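\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypo}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\Hp}{H_{ph}}
\newcommand{\Pp}{P_{ph}}
\newcommand{\bH}{\mathbf H}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Radiative decay of the nonrelativistic electron\\ in a constant magnetic field at arbitrary coupling}
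\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an electron with spin in a constant magnetic field, minimally coupled to massless photons. The coupling constant is any nonzero number and there is no infrared regularization. For a form factor without zeros, such as a Gaussian, we prove that the spectrum at fixed longitudinal momentum is purely absolutely continuous above its bottom. Thus every excited Landau level dissolves. The same holds for a one-electron atom with an extended nucleus in the magnetic field, at all energies, including those above the ionization threshold. For a cutoff supported in $|k|\le\Lambda$ these statements hold up to energy $\Lambda$ above the ground state energy. Without electric potential we also prove asymptotic completeness up to arbitrarily soft photons: every state of excitation energy less than $\min(\Lambda,mc^2/2)$ evolves into an electron in the lowest dressed Landau band and free photons.

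\textbf{AMS} classification numbers: \textbf{81V10, 81Q10, 81U99}
\end{abstract}

\tableofcontents

\section{Introduction}

Let an electron of spin $\frac12$ move in $\R^3$ in a constant magnetic field $(0,0,b)$, $b\ne0$, and in an electric potential $V$, and let it interact with photons. We use units in which $\hbar=c=m=1$ and absorb the charge in $b$ and $V$. The Hamiltonian is
\begin{equation}\label{H}
H=\tfrac12\big(\sigma\cdot(\Pi-gA(x))\big)^2+V(x)+\Hp,\qquad
\Pi=\big(p_1+\tfrac b2x_2,\ p_2-\tfrac b2x_1,\ p_3\big).
\end{equation}
It acts in $L^2(\R^3,\C^2)\otimes\F$, where $\F$ is the symmetric Fock space over $L^2(\R^3,\C^2)$. Here $p=-i\nabla_x$, $x=(x',x_3)$, and $\sigma$ is the vector of Pauli matrices. The photon energy and momentum are $\Hp=d\Gamma(|k|)$ and $\Pp=d\Gamma(k)$, and
\[
A(x)=\frac1{2\pi}\sum_{\mu=1,2}\int\frac{\rho(k)}{|k|^{1/2}}\,\epsilon_\mu(k)\big(e^{-ik\cdot x}a^*_\mu(k)+e^{ik\cdot x}a_\mu(k)\big)\,dk .
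\]
The function $\rho$ is an ultraviolet cutoff. The real polarization vectors $\epsilon_\mu(k)$ depend only on $k/|k|$ and are smooth off the $k_3$-axis. If $V$ is independent of $x_3$, then $P_3=p_3+P_{ph,3}$ is conserved and $H\simeq\int^\oplus H(P)\,dP$.

For $g=0$ there are eigenvalues at arbitrarily high energies. If $V=0$, the Landau levels are eigenvalues of $H(P)$. If $V$ is an attractive, axially symmetric atomic potential, then $H$ has infinitely many eigenvalues above the ionization threshold \cite{AHS1}. One expects cyclotron radiation to destroy all these states as soon as $g\neq0$, and to bring the electron down to its lowest band. The aim of this article is to prove this.

The spectral analysis of $H(P)$ was begun by Amour, Gr\'ebert and Guillot \cite{AGG}. For small $g$ and $P$, and with an infrared regularization, they constructed a ground state and showed that the absolutely continuous spectrum is a half-line. Their result does not exclude eigenvalues or singular continuous spectrum in that half-line. With Faupin \cite{AFGG} they removed the regularization, still for small $g$ and $P$, and found that a ground state exists exactly when the group velocity vanishes. Both papers need a potential which binds the electron transversally, so the Landau problem $V=0$ is left out.

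For minimally coupled models the instability of excited states has, to our knowledge, been published only for small coupling. See \cite{BFS,FP,FGSi} for atoms below the ionization threshold and \cite{CFFS} for a slow free electron. The Mourre theory of \cite{GGM} allows any coupling, but it concerns confined, linearly coupled systems and does not exclude eigenvalues. Asymptotic completeness is known for massive bosons or with an infrared cutoff \cite{DG,FGS2}, for the weakly coupled massless spin-boson model \cite{DGK}, and for weakly coupled atoms under an assumed bound on the photon number \cite{FS}.

Our proof uses neither perturbation theory nor a Fermi golden rule. A vector in the singular spectral subspace emits no photons. The magnetic field prevents transverse propagation at every energy, and this makes the emission amplitudes analytic in the photon frequencies. We continue the two-photon amplitude to the region where one photon is absorbed. This is the crossing idea of dispersion theory \cite{GGT}. It shows that Compton scattering cannot lower the energy of the vector. At high frequency the Compton amplitude reduces to the spin, position and velocity operators of the electron, and we deduce that no operator at all can lower the energy. For completeness we apply the same argument to a limit of states at large times, chosen by minimizing the energy in the spirit of \cite{DG}.

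Some questions are not settled here. Our completeness theorem holds at every positive energy resolution, but it does not identify the infrared representation of the unresolved photons. It is restricted to $V=0$ and to energies at which the electron is slower than light. We assume $V$ to be smooth, which excludes a point nucleus.

\section{Definition of the model and self-adjointness}

\subsection{The model}

Throughout, $b\neq0$, $g\ne0$, and the following hypotheses are in force.

\begin{hypo}\label{hV}
$V$ is real, smooth, and bounded together with all its derivatives. It tends to $0$ as $|x'|\to\infty$, uniformly in $x_3$.
\end{hypo}

\begin{hypo}\label{hrho}
$\rho$ is real and radial, and $|\rho(k)|\le Ce^{-c|k|}$ for some $c>0$. There is $\Lambda\in(0,\infty]$ such that $\rho$ is continuous and nonzero for $0<|k|<\Lambda$ and vanishes for $|k|>\Lambda$.
\end{hypo}

Hypothesis \ref{hV} allows $V=0$ and the Coulomb potential of a smooth, compactly supported charge distribution. Hypothesis \ref{hrho} allows a Gaussian, a sharp cutoff, and also an infrared regularization.

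We conjugate \eqref{H} by $e^{ix\cdot\Pp}$, so that photon positions are measured from the electron. This gives
\begin{equation}\label{Hco}
H=\tfrac12(\sigma\cdot v)^2+V+\Hp,\qquad v=\Pi-\Pp-gA(0).
\end{equation}
With $B=(\nabla\wedge A)(0)$ and $e_3=(0,0,1)$ we have
\begin{equation}\label{vv}
v\wedge v=i(be_3+gB),\qquad(\sigma\cdot v)^2=v^2-\sigma\cdot(be_3+gB).
\end{equation}
We use this picture unless the contrary is stated. We write $a(f)=\sum_\mu\int\bar f_\mu a_\mu\,dk$, and sums over $\mu$ are understood in integrals over $k$. Dot products of complex vectors are bilinear, and $\C^2$ is identified with $\C^2\times\{0\}$.

\subsection{The reduced Hamiltonian}

If $V$ is independent of $x_3$, the reduced Hamiltonian $H(P)$ is obtained from \eqref{Hco} by replacing $\Pi_3$ with the number $P$. It acts in $L^2(\R^2,\C^2)\otimes\F$. In Sections \ref{sa} and \ref{proof} the letter $H$ stands for either \eqref{Hco} or $H(P)$, and $\HH$ for the corresponding space. For $k\in\C^3$ we put
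\[
H_k=H+k\cdot v+\tfrac12k\cdot k ,
\]
which amounts to replacing $v$ by $v+k$. For $q\in\R^2$ we have $H_q=e^{-iq\cdot x}He^{iq\cdot x}$.

Let $Y=b^{-1}(-\Pi_2,\Pi_1)$, so that $[Y_j,\Pi_l]=i\delta_{jl}$. The two components of the guiding centre $x'-Y$ form a canonical pair, up to a factor, and commute with $\Pi$. If $V=0$ they are conserved \cite{AHS2}, and also $H_q=e^{-iq\cdot Y}He^{iq\cdot Y}$.

\subsection{Self-adjointness}\label{sa}

Put $N=1+\Pi^2+\Hp$ and $\|\phi\|_m=\|N^m\phi\|$, and let $\D$ be the Fr\'echet space $\bigcap_mD(N^m)$. We define $H$ as the Friedrichs extension from $\D$. Let $\Theta$ be any of the operators $1+\Hp$, $(1+\Pi_j^2)^{1/2}$. The fields $A(0)$ and $B$ are bounded relative to $\Hp^{1/2}$, and $|\Pi_j|\le|\Pi_j-P_{ph,j}|+\Hp$. Hence \eqref{vv} gives the form bounds
\begin{equation}\label{form}
v^2\le C(H+C),\qquad\Theta\le C(H+C),
\end{equation}
with $C$ independent of $P$. In particular $H_k$ is closed on $D(H)$.

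Self-adjointness for all $g$ is well known \cite{Hi,Ku}. We need the following form of it.

\begin{lemma}\label{reg}
For $m\ge\frac12$ and $\phi\in D(H)$,
\begin{equation}\label{ell}
\|\Theta^{m+1/2}\phi\|\le C\big(\|\Theta^{m-1/2}(H_k-z)\phi\|+\|\Theta^m\phi\|\big),
\end{equation}
where $C$ is locally uniform in $(k,z)$ and independent of $P$. Consequently $\D=\bigcap_mD(H^m)$ with the same topology, and $H$ is essentially self-adjoint on $\D$.
\end{lemma}

\begin{proof}
Let $\Theta_s=\Theta(1+s\Theta)^{-1}$, $0<s\le1$. If $X$ is one of $v_j$, $B_j$, $V$, then $[X,\Theta_s^m]\Theta_s^{-m}$ is bounded uniformly in $s$. For $\Theta=1+\Hp$ this follows from $a(k)f(\Hp)=f(\Hp+|k|)a(k)$ and the decay of $\rho$. For the other choices it follows from $[\Pi_1,\Pi_2]=ib$ and the boundedness of the derivatives of $V$. With \eqref{form} we obtain
\[
\re\la\Theta_s^{2m}\phi,(H_k-z)\phi\ra\ge c\|\Theta^{1/2}\Theta_s^m\phi\|^2-C\|\Theta_s^m\phi\|^2,
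\]
first on $\D$ and then, as an inequality between forms, on the form domain. The Schwarz inequality and $s\to0$ give \eqref{ell}. By induction $\bigcap_mD(H^m)$ embeds continuously in each $D(\Theta^m)$, hence in $\D$. The converse holds because $H$ is continuous on $\D$.
\end{proof}

\section{Main results}

Let $E_0$ be the bottom of the spectrum of \eqref{H}. If $V$ is independent of $x_3$, let $E(P)=\inf\spec H(P)$. Since $E(P)-P^2/2$ is concave, $E$ is continuous and $E_0=\inf E$.

\begin{theorem}\label{main}
Let $b\ne0$ and $g\ne0$, and assume Hypotheses \ref{hV} and \ref{hrho}.
\begin{itemize}
\item[(a)] Suppose that $V$ is independent of $x_3$. For every $P\in\R$ the spectrum of $H(P)$ is $[E(P),\infty)$, and it is purely absolutely continuous in $(E(P),E_0+\Lambda)$.
\item[(b)] Suppose that $V$ is not invariant under any nonzero translation along the $x_3$-axis. Then the spectrum of $H$ is $[E_0,\infty)$, and it is purely absolutely continuous in $(E_0,E_0+\Lambda)$.
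\end{itemize}
In particular, if $\Lambda=\infty$, these operators have no excited eigenvalue and no singular continuous spectrum.
\end{theorem}

The next two results describe the dynamics in the Landau problem. The first says that in the long run no operation performed near the electron can extract energy. This is the algebraic characterization of a ground state.

\begin{theorem}\label{relax}
Let $V=0$ and $P\in\R$. Let $\psi$ have compact spectral support for $H(P)$ in $(-\infty,E_0+\Lambda)$, and put $\psi_t=e^{-itH(P)}\psi$. Let $X$ be a polynomial in the $\sigma_j$, the $v_j$, and operators $a(f)$, $a^*(f)$ with $f$ bounded and compactly supported in $\{|k|<\Lambda\}$. Then
\[
\liminf_{T\to\infty}\frac1T\int_0^T\re\la\psi_t,X^*[H(P),X]\psi_t\ra\,dt\ge0 .
\]
\end{theorem}

Let $\mathcal L_\varepsilon$ be the space of vectors of bounded energy in $\Ran\one_{[0,\varepsilon]}(H-E(P_3))$. These describe an electron in the lowest dressed Landau band, up to an unresolved energy $\varepsilon$. Let $\mathcal T$ be the space of smooth photon wave functions with compact support off the $k_3$-axis. The following statement refers to the original picture \eqref{H}.

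\begin{theorem}\label{AC}
Let $V=0$ and suppose in addition that $\rho$ is a Schwartz function. Let $\psi$ belong to the spectral subspace $\{H<E_0+\min(\Lambda,\frac12)\}$, and let $\varepsilon>0$. Then there are finitely many $\phi_i\in\mathcal L_\varepsilon$ and $f_{ij}\in\mathcal T$ such that
\[
\limsup_{t\to+\infty}\Big\|e^{-itH}\psi-\sum_i\prod_{j=1}^{n_i}a^*(e^{-it|k|}f_{ij})\,e^{-itH}\phi_i\Big\|\le\varepsilon .
\]
\end{theorem}

When $\rho(0)\neq0$ one does not expect to be able to replace $\mathcal L_\varepsilon$ by $\mathcal L_0$, since a moving charge has no ground state in Fock space \cite{HH,AFGG}.

\section{Proof of the main theorem}\label{proof}

For Theorems \ref{relax} and \ref{AC} we have to treat approximate eigenvectors as exact ones. We do so with an ultrapower.

Let $V=0$ and $H=H(P)$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and a Hilbert space $\mathfrak M$, on which our operators will act trivially. Consider the sequences in $\mathfrak M\otimes\HH$ which are bounded in every norm $\|\cdot\|_m$, with the scalar product $\lim_{\mathcal U}\la\phi_n,\phi'_n\ra$. Dividing out the null sequences and completing, we get a Hilbert space which we call a \emph{limit space}.

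Continuous operators on $\D$ act on sequences term by term, and by interpolation they preserve null sequences. Through their resolvents, $N$, $\Hp$ and $H_k$ ($k$ real) define self-adjoint operators in the limit space, where we again put $\D=\bigcap_mD(N^m)$. All algebraic identities and norm inequalities on $\D$ pass to the limit. This includes the Hilbert--Schmidt bounds
\[
\sum_i\|a(f_i)\phi\|_m^2\le C\|\phi\|_{m+1}^2
\]
for orthonormal $f_i$ supported in a fixed compact subset of $\R^3\setminus\{0\}$. Hence $a(k)\phi$ and $a(k)a(k')\phi$ are still locally square integrable $\D$-valued functions, and they obey the usual commutation relations almost everywhere. We have
\begin{equation}\label{fatou}
\int|k|\,\|a(k)\phi\|^2dk\le\la\phi,\Hp\phi\ra .
\end{equation}
Equality may fail, because photons can escape to infinity along a sequence.

In this section we work either in $\HH$ or in a limit space. For $q\in\R^2$ we put $U(q)=e^{iq\cdot x}$ in the first case and $U(q)=e^{iq\cdot Y}$ in the second. In both cases $U(q)$ is strongly continuous, preserves $\D$, commutes with $\sigma$ and $a(k)$, and satisfies $U(q)^*H_kU(q)=H_{k+q}$. Let $\mathfrak h$ be the space of photon wave functions supported in $\{|k|\le\Lambda\}$ with $\int(1+|k|^{-1})|f|^2<\infty$.

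\begin{theorem}\label{key}
Let the spectral measure of $\psi$ for $H$ be singular and supported in $[\lambda,\lambda']$, where $\lambda'<E_0+\Lambda$. Let $\K$ be the closure of the smallest linear space which contains $\psi$ and is invariant under
\begin{equation}\label{gens}
\sigma_1,\ \sigma_2,\ \sigma_3,\quad U(q)\ \ (q\in\R^2),\quad\sigma\cdot v,\quad(H\pm3i)^{-1}.
\end{equation}
Then the following hold.
\begin{itemize}
\item[(i)] The projection $Q$ onto $\K$ commutes with $H$, $\sigma_j$ and $U(q)$. On $\D$ it commutes with $v_j$, with $\Hp+V$, and with $a(f)$ and $a^*(f)$ for all $f\in\mathfrak h$.
\item[(ii)] $H\ge\lambda$ on $\K$.
\end{itemize}
\end{theorem}

We first deduce Theorems \ref{main} and \ref{relax}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi\in\D$ be an approximate ground state, and let normalized functions $f_n$ concentrate at a point $q\in\R^2\setminus\{0\}$. Then the vectors $U(q)a^*(f_n)\phi$ are approximate eigenvectors with the energy raised by $|q|$. So the spectrum is a half-line.

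Let $\HH^<$ be the subspace with no photon of momentum $|k|>\Lambda$. Such photons do not interact. Hence $\HH^<$ reduces $H$, and
\begin{equation}\label{free}
H\ge E_0+\Lambda\quad\text{on }(\HH^<)^\perp .
\end{equation}
If the theorem is false, there is a vector $\psi\ne0$ as in Theorem \ref{key} with $\lambda>\inf\spec H$. It lies in $\HH^<$, so $\K\subset\HH^<$. By (i) and the irreducibility of the Fock representation, $Q=Q_{el}\otimes1$ on $\HH^<$. Therefore $Q$ commutes with $\Hp$, $\Pp$ and $A(0)$, and by (i) again $Q_{el}$ commutes with $\Pi$, $V$, $x'$ and $\sigma$.

In case (a) these operators act irreducibly. In case (b) $Q_{el}$ commutes with $p$, hence with all translates of $V$. These separate the points of $\R^3$, so $Q_{el}$ commutes with $x$. In both cases $\K=\HH^<$. Now (ii) and \eqref{free} give $H\ge\lambda$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relax}]
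Fix $\lambda'<E_0+\Lambda$ above the spectral support of $\psi$, and $\gamma>0$. We claim that there is $\eta>0$ such that $\re\la\phi,X^*[H,X]\phi\ra\ge-\gamma\|\phi\|^2$ whenever the spectral support of $\phi$ lies in a subinterval of $[E_0,\lambda']$ of length $\eta$. Otherwise we would obtain a unit vector $\Psi$ in a limit space with $H\Psi=\lambda\Psi$ and $\la X\Psi,(H-\lambda)X\Psi\ra\le-\gamma$. This contradicts Theorem \ref{key}, since $X\Psi\in\K$.

Let $M_T$ be the time average of $e^{itH}X^*[H,X]e^{-itH}$ over $[0,T]$, compressed to $\{H\le\lambda'\}$. Then $\|[H,M_T]\|=O(1/T)$. Take a finite smooth partition $\sum\chi_j^2=1$ of $[E_0,\lambda']$ with supports of length at most $\eta$. Then $M_T=\sum\chi_j(H)M_T\chi_j(H)+o(1)$, so $\re M_T\ge-\gamma-o(1)$.
\end{proof}

Assertion (i) of Theorem \ref{key} is elementary and is proved next. Assertion (ii) occupies the rest of the section.

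\subsection{Proof of (i) of Theorem \ref{key}}

Clearly $Q$ commutes with $H$, $\sigma_j$ and $U(q)$, so it preserves $\D$. The linear space which defines $\K$ is a core for $H|_\K$, and $\sigma\cdot v$ is symmetric and $H$-bounded. Hence $\sigma\cdot v$ belongs to the algebra $\mathcal C$ of operators on $\D$ which commute with $Q$. So do $v_j=\frac12\{\sigma_j,\sigma\cdot v\}$, $\Hp+V=H-\frac12(\sigma\cdot v)^2$ and, by \eqref{vv}, $B_j$.

Write $\varphi(f)=a(f)+a^*(f)$ and $B_j=\varphi(\beta_j)$. Here $\beta_j$ is a constant multiple of $\rho|k|^{-1/2}(k\wedge\epsilon_\mu)_j$. We have
\[
i[\Hp+V,\varphi(f)]=\varphi(i|k|f),\qquad i[v_l,\varphi(f)]=-\varphi(ik_lf)+\text{const}.
\]
Thus $\mathcal C$ contains $\varphi(f)$ for $f$ in the real span of the functions $(i|k|)^l(ik)^\alpha\beta_j$.

This span is dense in $\mathfrak h$. Indeed, suppose that a continuous functional $f\mapsto\re\int\bar hf$ vanishes on it. By the decay of $\rho$, the function $\re\int\bar h\beta_je^{it|k|+ik\cdot y}dk$ is real analytic in $(t,y)$. All its derivatives vanish at the origin, so it is zero. Its positive and negative frequency parts vanish separately, and we get $h=0$ on $\{|k|<\Lambda\}$.

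Since $\varphi(f)\phi$ is continuous in $f\in\mathfrak h$ for $\phi\in\D$, assertion (i) follows. \qed

\subsection{Fundamental estimates}

The magnetic field enters the proof of (ii) only through the next lemma, which is an estimate of Combes--Thomas type \cite{CT}.

\begin{lemma}\label{res}
\begin{itemize}
\item[(i)] For all $k\in\C^2\times\R$ and $z\notin[E_0,\infty)$ the inverse $R_k(z)=(H_k-z)^{-1}$ exists. It is continuous in $(k,z)$ and holomorphic in $(k_1,k_2,z)$.
\item[(ii)] For every $c>0$ there is $C$ such that $\|R_k(z)\|\le C|\im z|^{-3}$ whenever $|\im k|\le c|\im z|$ and $0<|\im z|\le C^{-1}(1+|z|)^{-2}$.
\end{itemize}
For $k$ and $z$ in bounded sets, the same statements hold for $R_k(z)$ as a map from $\D$ to $\D$.
\end{lemma}

\begin{proof}
It suffices to work in $\HH$. The last sentence follows from \eqref{ell}. Continuity and holomorphy are automatic once the inverse exists. The real part of $k$ can be removed by a unitary conjugation and a shift of $P$. So let $k=sn$, with $s\in\C$ and $n\in\R^2$ a unit vector.

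Let $y$ be $n\cdot x$, or $n\cdot Y$ if $V=0$. Suppose that $H=\tilde H+W$, where $W$ is bounded, commutes with $y$, and vanishes for large $|y|$. Suppose that $\tilde R=(H_{sn}-W-z)^{-1}$ exists for $s$ in a strip around the real axis. Then
\begin{equation}\label{RW}
R_{sn}(z)=\tilde R-\tilde RW\tilde R+\tilde R\,(We^{-isy})(H-z)^{-1}(e^{isy}W)\,\tilde R
\end{equation}
in that strip. Indeed, for real $s$ this is the second resolvent identity. The right side is holomorphic in $s$, so it remains an inverse of $H_{sn}-z$.

(i) First let $V=0$ and $y=n\cdot Y$. By \eqref{form}, $H\ge|y|/C_0-C_0$ for some $C_0$. Take $W=-M\one_{\{|y|\le C_0M\}}$. The real part of $H_{sn}-W$ is at least $M-C_0-\frac12(\im s)^2$. So $\tilde R$ exists in any given strip if $M$ is large, and \eqref{RW} applies.

For general $V$, magnetic translations to infinity show that $E_0$ is at most its value for $V=0$. Write $V=W+V_1$, where $W$ is smooth and vanishes for large $|x'|$. By Hypothesis \ref{hV} we can make $\|V_1\|_\infty$ and $\|\nabla V_1\|_\infty$ as small as we like. Then $\tilde R$ exists in the given strip by a Neumann series, and we use \eqref{RW} with $y=n\cdot x$.

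(ii) Take the same decomposition with $\|\nabla V_1\|_\infty\le|b|/(4c)$. By \eqref{RW} it suffices to prove $\|\tilde R\|\le2/|\im z|$ for $s=i\eta$, $|\eta|\le c|\im z|$. Let $\phi\in\D$, $\|\phi\|=1$, and
\[
f=(\tilde H+i\eta\,n\cdot v-\tfrac12\eta^2-z)\phi .
\]
We may assume $\|f\|\le|\im z|$. By \eqref{form} and \eqref{ell},
\[
\|v\phi\|+\|Y\phi\|\le C_1(1+|z|),\qquad\|(\tilde H-\re z)\phi\|\le C_1(1+|z|)|\im z| .
\]
The operator $i[\tilde H,n\cdot Y]-n\cdot v=i[V_1,n\cdot Y]$ has norm at most $1/(4c)$. Therefore
\[
|\la\phi,n\cdot v\,\phi\ra|\le\frac1{4c}+2C_1^2(1+|z|)^2|\im z|\le\frac1{2c}
\]
if $C$ is large. It follows that $\|f\|\ge|\im\la\phi,f\ra|\ge\frac12|\im z|$.
\end{proof}

\subsection{Analytic continuation}

We need a classical fact of Hartogs type. It requires no growth condition near the real axis.

\begin{lemma}\label{hartogs}
Let $\Delta\subset\C$ be a disc centred at $w_0\in\R$, and let $O'\subset\C^d$ be a domain containing a real cube $J$ of dimension $d$. Let $f$ be a holomorphic function on $(\Delta\setminus\R)\times O'$ with values in a Banach space. Suppose that for $\zeta\in J$ the functions $f(\cdot,\zeta)$ extend holomorphically to $\Delta$, with a common bound. Then $f$ extends holomorphically to a neighbourhood of $\{w_0\}\times O'$. If $f$ depends continuously on a parameter in a compact set, and the bound is uniform in it, then so does the extension.
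\end{lemma}

\begin{proof}
Let $3r$ be the radius of $\Delta$, and let $c^\pm_m(\zeta)$ be the Taylor coefficients of $f$ at $w=w_0\pm ir$. For every $r'<r$ they are $O(r'^{-m})$ locally uniformly in $O'$. On $J$ they are $O((2r)^{-m})$. By the two constants theorem, on each compact subset of $O'$ they are $O(r''^{-m})$ for some $r''>r$. So both Taylor series converge uniformly near $w_0$. They agree for $\zeta\in J$, hence for all $\zeta$.
\end{proof}

In the next lemma $O\subset\C\times\C^d$ is open, with points $(w,\zeta)$, and $O_0$ is an open subset of $O\cap\R^{1+d}$. A further real parameter $\kappa$ ranges over a compact cube $I$. We call a function on $O\times I$ \emph{analytic} if it is continuous, and holomorphic in $(w,\zeta)$.

\begin{lemma}\label{cont}
Let $L$ be a bounded self-adjoint operator with purely singular spectrum in a Hilbert space $\mathcal S$. Let $k$ and $F$ be analytic on $O\times I$, with values in $\C^2\times\R$ and in the continuous maps from $\mathcal S$ to $\D$. Assume that $k$ is real on $O_0\times I$, and that:
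\begin{itemize}
\item[(a)] there is a continuous linear map $A:\mathcal S\to L^2_{loc}(O_0\times I;\D)$ with
\begin{equation}\label{syl}
(H_k-w)A-AL=F ;
\end{equation}
\item[(b)] for every real $w\ge E_0-\sup\spec L$, the slice of $O$ at $w$ is empty, or is connected and meets $O_0$.
\end{itemize}
Then \eqref{syl} has an analytic solution $Z$ on $O\times I$, of the same type as $F$, such that $Z\phi=A\phi$ almost everywhere on $O_0\times I$ for each $\phi\in\mathcal S$.
\end{lemma}

\begin{proof}
If $w$ is not real, or if $w<E_0-\sup\spec L$, the unique solution is
\[
Z=\frac1{2\pi i}\oint R_k(w+u)F(u-L)^{-1}du ,
\]
where the contour closely surrounds $\spec L$. It is analytic by Lemma \ref{res}(i). We have to continue it across the remaining real values of $w$.

For $s\ge0$ and $\pm\im w\ge0$, with $s+|\im w|>0$, let $Z^\pm_s$ be given by the same formula with $R_k(w\pm is+u)$. Near a point of $O_0$, and for real $\zeta$, we have $|\im k|\le c|\im w|$. By Lemma \ref{res}(ii), $Z_s^\pm=O(|\im w|^{-4})$ there, uniformly for small $s$. So the distributional boundary values of $Z_s^\pm$ in $w$ exist and are continuous in $(\zeta,\kappa,s)$, up to $s=0$. The boundary values of $Z$ are therefore the limits, as $s\to0$, of the functions $Z^\pm_s$ at real $w$.

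Let $J$ be a compact cube in $O_0$, and let $\bH$ be the self-adjoint operator $H_k-w$ in the $L^2$ space of vector-valued functions on $J\times I$. Conjugation by $U(k_1,k_2)$ turns it into $H_{k_3e_3}-w$, and $k_3$ depends only on $\kappa$ there. Hence $\bH$ is purely absolutely continuous. By \eqref{syl},
\[
A-Z^\pm_s=s\int_0^\infty e^{-st}e^{\mp it\bH}Ae^{\pm itL}dt\quad\text{on }J\times I .
\]
The right side is bounded as $s\to0$. Each of its weak limit points intertwines $L$ with $\bH$, and so is zero because $L$ is singular. Thus both boundary values of $Z$ equal $A$.

It follows that for each real $(\zeta,\kappa)$ near our point, $Z$ has no jump in $w$ and extends holomorphically to a small disc with real diameter $[\alpha,\beta]$. The maximum principle, applied to $(w-\alpha)^4(w-\beta)^4Z$, gives a uniform bound on a smaller disc. By (b) and Lemma \ref{hartogs}, used in each norm $\|\cdot\|_m$, the extension propagates along the whole slice. The equation persists by continuity.
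\end{proof}

\subsection{Photon amplitudes}

Let $0<\delta<\min(1,\Lambda/4)$ and put
\begin{align*}
\Omega_1&=\{\omega\in\C:|\im\omega|<1\}\setminus[-\delta,\infty),\\
\Omega_2&=\{(\omega_1,\omega_2)\in\Omega_1^2:\omega_1+\omega_2\notin[-2\delta,\infty)\}.
\end{align*}
For $j=1,2$, $\omega_j\in\Omega_1$, $\theta_j\in\C$ and $\kappa_j\in[-\delta,\delta]$ define
\[
n_j=(\cos\theta_j,\sin\theta_j,0),\qquad r_j=\omega_j(1-\kappa_j^2/\omega_j^2)^{1/2},\qquad\ell_j=r_jn_j+\kappa_je_3 .
\]
Write $n^\perp=e_3\wedge n$, and choose the polarizations
\[
u_1=(r_1e_3-\kappa_1n_1)/\omega_1,\qquad u_2=n_2^\perp .
\]
Then $\ell_j\cdot\ell_j=\omega_j^2$ and $u_j\cdot\ell_j=0$.

We call a point \emph{physical} if $\theta_j$ is real and $-\Lambda<\omega_j<-\delta$. At physical points $\ell_j$ is real, $|\ell_j|=-\omega_j$, and $(\omega_j,\theta_j,\kappa_j)$ are local coordinates for $\ell_j$. There we put
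\[
A_j=-\frac{2\pi|\ell_j|^{1/2}}{g\rho(\ell_j)}\sum_\mu\big(u_j\cdot\epsilon_\mu(-\ell_j)\big)a_\mu(-\ell_j).
\]
The canonical commutation relations give
\begin{equation}\label{Av}
A_jv=(v+\ell_j)A_j+u_j,\qquad A_j\Hp=(\Hp-\omega_j)A_j .
\end{equation}
Hence we have the pull-through formulas (cf.\ \cite{Fr,AGG})
\begin{align}
A_jH&=(H_{\ell_j}-\omega_j)A_j+G_j(0),\label{pt1}\\
A_1A_2H&=(H_{\ell_1+\ell_2}-\omega_1-\omega_2)A_1A_2+G_1(\ell_2)A_2+G_2(\ell_1)A_1+u_1\cdot u_2,\label{pt2}
\end{align}
where
\[
G_j(q)=u_j\cdot(v+q)+\tfrac12(\sigma\cdot\ell_j)(\sigma\cdot u_j).
\]
The factor $g\rho(\ell_j)$ has dropped out, and the coefficients of these formulas are analytic. This is why neither the size of $g$ nor the regularity of $\rho$ matters.

We call $\phi\in\D$ \emph{admissible} if the following holds for every $\delta$. There are $\D$-valued functions $\phi_1,\phi_2$, analytic on $\Omega_1\times\C\times[-\delta,\delta]$, and $\phi_{12}$, analytic on $\Omega_2\times\C^2\times[-\delta,\delta]^2$, which equal $A_1\phi$, $A_2\phi$ and $A_1A_2\phi$ at almost all physical points.

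If $\Phi=(H-z)^{-1}\phi$, then \eqref{pt1} and \eqref{pt2} relate the amplitudes of $\Phi$ and $\phi$ by
\begin{align}
(H_{\ell_j}-z-\omega_j)\Phi_j&=\phi_j-G_j(0)\Phi,\label{e1}\\
(H_{\ell_1+\ell_2}-z-\omega_1-\omega_2)\Phi_{12}&=\phi_{12}-G_1(\ell_2)\Phi_2-G_2(\ell_1)\Phi_1-(u_1\cdot u_2)\Phi.\label{e2}
\end{align}
Let $\G$ be the space of admissible vectors in $\Ran\one_{[\lambda,\infty)}(H)$.

\begin{lemma}\label{adm}
\begin{itemize}
\item[(i)] The operators \eqref{gens} preserve admissibility.
\item[(ii)] The vector $\psi$ of Theorem \ref{key} belongs to $\G$.
\item[(iii)] Let $\phi\in\G$ and $\Phi=(H-z)^{-1}\phi$. Then \eqref{e1} and \eqref{e2} have $\D$-valued solutions which are analytic, in $z$ as well, on the set where $(\omega_1,\omega_2)\in\Omega_2$, $\theta_j\in\C$ and
\begin{equation}\label{dom}
z\notin[\lambda,\infty),\qquad z+\omega_j\notin[\lambda-\delta,\infty),\qquad z+\omega_1+\omega_2\notin[\lambda-2\delta,\infty).
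\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) The operators $\sigma_j$ and $U(q)$ commute with $A_1$ and $A_2$. For $\sigma\cdot v$ use \eqref{Av}. For $z=\pm3i$ solve \eqref{e1} and \eqref{e2} by Lemma \ref{res}(i); the spectral parameters are never real.

For (ii) and (iii) we use Lemma \ref{cont}, with $O_0$ the set of physical points (and $z$ real in (iii)). Each domain is defined by convex conditions, and by requiring some linear functions with real coefficients to avoid half-lines $[c,\infty)$. Such a domain, and each of its slices, is star-shaped with respect to any of its real points. So for (b) we only have to find a physical point in each slice.

(ii) Let $\mathcal S$ be the cyclic subspace of $\psi$ for $H$, and $L=H|_{\mathcal S}$. Formula \eqref{pt1} has the form \eqref{syl} with $w=\omega_j$ and $F=-G_j(0)$. Condition (b) holds because $E_0-\lambda'>-\Lambda$. We obtain analytic continuations $Z_j$ of $A_j|_{\mathcal S}$. Next, \eqref{pt2} has the form \eqref{syl} with $w=\omega_1+\omega_2$ and
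\[
F=-G_1(\ell_2)Z_2-G_2(\ell_1)Z_1-u_1\cdot u_2 .
\]
For $-\Lambda<w<-2\delta$ we get a physical point by taking $\omega_1=\omega_2=w/2$.

(iii) Take $\mathcal S=\C$ and $L=0$. The function $\Phi$ is holomorphic off $[\lambda,\infty)$. Apply Lemma \ref{cont} first to \eqref{e1}, with $w=z+\omega_j$ and the first two conditions of \eqref{dom}. Then apply it to \eqref{e2}, with $w=z+\omega_1+\omega_2$. Each nonempty real slice contains a physical point, with the $\omega_j$ slightly smaller than $-\delta$ and $z<\lambda$.
\end{proof}

\subsection{Compton scattering at high frequency}

Let $q\in\R^2$. Let $M(w,z)$ be a smooth, compactly supported function on $\R^2$, whose values are bounded operators from some $D(H^m)$ to the Hilbert space. Write $M(w,z)=\iint e^{isw+itz}\hat M(s,t)\,ds\,dt$ and put
\[
[M]_q=\iint e^{isH_q}\hat M(s,t)e^{itH}ds\,dt .
\]
This double operator integral is continuous in the $C^3$ norm of $M$ when the support is fixed. If $M=\chi_1(w)\chi_2(z)X$, it equals $\chi_1(H_q)X\chi_2(H)$.

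\begin{lemma}\label{compton}
Let $\phi\in\G$ and $q\in\R^2$. Let $\chi$ be smooth and compactly supported in $\{w<\lambda-3\delta,\ z>\lambda-\delta,\ z-w<|q|\}$. Put
\[
\nu=w-z,\qquad n_\pm(\nu)=|q|^{-2}\big(\nu q\pm(|q|^2-\nu^2)^{1/2}q^\perp\big).
\]
Then, for both signs,
\begin{equation}\label{vertex}
\big[\chi\,\sigma\cdot\big(v+\tfrac12q-n_\pm(\nu)\big)\big]_q\,\phi=0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a sign and write $n=n_\pm(\nu)$. For large $\tau$ take $\kappa_1=\kappa_2=0$ and
\begin{gather*}
\omega_1=\tau+i\tau^{-3},\qquad\omega_2=\nu-\omega_1,\\
n_2=n_\pm\Big(\nu+\frac{|q|^2-\nu^2}{2\omega_2}\Big),\qquad n_1=n_2+\frac{q-\nu n_2}{\omega_1}.
\end{gather*}
One checks that $n_j\cdot n_j=1$, so these vectors correspond to complex angles $\theta_j$. Moreover $\ell_1+\ell_2=q$, $z+\omega_1+\omega_2=w$ and $u_1\cdot u_2=0$.

We let $(w,z)$ vary in the complex $\tau^{-4}$-neighbourhood $\mathcal N$ of the support of $\chi$. There $|\im(z+\omega_j)|$ is of the order of $\tau^{-3}$, and $|\im\ell_j|=O(\tau^{-3})$. By Lemma \ref{res}, the operators $R_j=R_{\ell_j}(z+\omega_j)$ are holomorphic in $\mathcal N$, and $\|R_j\|\le C\tau^9$.

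Solve \eqref{e1} for $\Phi_j$ and insert the result in \eqref{e2}. For real $w$ and nonreal $z$ in $\mathcal N$ the conditions \eqref{dom} hold, and we get
\begin{equation}\label{FT}
(H_q-w)\Phi_{12}=F_0-T\,(H-z)^{-1}\phi ,
\end{equation}
where
\begin{align*}
F_0&=\phi_{12}-G_1(\ell_2)R_2\phi_2-G_2(\ell_1)R_1\phi_1,\\
T&=-G_1(\ell_2)R_2G_2(0)-G_2(\ell_1)R_1G_1(0).
\end{align*}
Both $F_0$ and $T$ are holomorphic in all of $\mathcal N$, because $\omega_1$ and $\omega_2$ are nonreal and $\re\nu<-2\delta$. The operator $T$ is the Compton amplitude.

For a smooth, compactly supported vector function $f(w)=\int e^{isw}\hat f(s)\,ds$, consider the vector $\int e^{isH_q}\hat f(s)\,ds$. An integration by parts shows that it vanishes if $f=(H_q-w)f_1$ with $f_1\in C_0^\infty(\R;\D)$. By Lemma \ref{adm}(iii) this applies to \eqref{FT}, taken at $z=z_0\pm i\eta$ and multiplied by $\chi(w,z_0)$. Integrate over $z_0$, subtract the results for the two signs, and let $\eta\to0$. The contribution of $F_0$ cancels. We may replace $T(w,z_0\pm i\eta)$ by $T(w,z_0)$, since the integral of $\eta\|(H-z_0\mp i\eta)^{-1}H^m\phi\|$ over a bounded set of $z_0$ is $O(\eta^{1/2})$. Stone's formula now gives
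\begin{equation}\label{T0}
[\chi T]_q\,\phi=0 .
\end{equation}

It remains to let $\tau\to\infty$. We have $H_{\ell_j}-z-\omega_j=\frac12\omega_j^2(1+W_j)$, with
\[
W_j=2\omega_j^{-1}(n_j\cdot v-1)+2\omega_j^{-2}(H-z).
\]
As an operator on $\D$, $W_j$ is $O(\tau^{-1})$. For every $K$,
\[
R_j=2\omega_j^{-2}\sum_{l<K}(-W_j)^l+R_j(-W_j)^K .
\]
By \eqref{form}, $\|vR_j\|$ is also bounded by a power of $\tau$. So the remainder contributes $O(\tau^{C-K})$ to $T$ in $\mathcal N$, with $C$ independent of $K$. By Cauchy's estimates it is negligible in $C^3$ on the support of $\chi$ when $K$ is large.

For the leading terms put
\[
\gamma_1=(\sigma\cdot n_1)\sigma_3=-i\sigma\cdot n_1^\perp,\qquad\gamma_2=(\sigma\cdot n_2)(\sigma\cdot n_2^\perp)=i\sigma_3 .
\]
Then $\gamma_1\gamma_2=-\gamma_2\gamma_1=i\sigma\cdot n_1$, and
\begin{gather*}
G_1(0)=G_1(\ell_2)=\tfrac12\omega_1\gamma_1+v_3,\\
G_2(0)=\tfrac12\omega_2\gamma_2+n_2^\perp\cdot v,\qquad G_2(\ell_1)=G_2(0)+n_2^\perp\cdot q .
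\end{gather*}
Since $n_j=n+O(\tau^{-1})$, we find, up to $O(\tau^{-2})$,
\begin{align*}
G_1(\ell_2)R_2G_2(0)&=-\tfrac12\gamma_1\gamma_2+\tau^{-1}\big(-\gamma_1\gamma_2(n\cdot v-1+\tfrac\nu2)+\gamma_1\,n^\perp\!\cdot v-\gamma_2v_3\big),\\
G_2(\ell_1)R_1G_1(0)&=-\tfrac12\gamma_2\gamma_1+\tau^{-1}\big(\gamma_2\gamma_1(n\cdot v-1+\tfrac\nu2)+\gamma_1\,n^\perp\!\cdot(v+q)-\gamma_2v_3\big).
\end{align*}
The terms of order one cancel exactly. Using $\nu=n\cdot q$ we obtain
\[
\tau T\longrightarrow2i\,\sigma\cdot\big(v+\tfrac12q-n\big)\quad\text{in }C^3 .
\]
Together with \eqref{T0} this proves \eqref{vertex}.
\end{proof}

\subsection{Proof of (ii) of Theorem \ref{key}}

Since $\psi\in\G$, it suffices to show that the operators \eqref{gens} preserve $\G$. They preserve admissibility by Lemma \ref{adm}(i), so only the spectral condition has to be checked. For the resolvents it is obvious.

Let $\phi\in\G$, $\chi_1\in C_0^\infty(-\infty,\lambda-3\delta)$ and $\chi_2\in C_0^\infty(\lambda-\delta,\infty)$. Subtracting the two identities \eqref{vertex}, we get
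\begin{equation}\label{sq}
\chi_1(H_q)\,(\sigma\cdot q^\perp)\,\chi_2(H)\phi=0
\end{equation}
as soon as $|q|$ exceeds a constant determined by the supports. In other words, given a bounded interval below $\lambda-3\delta$, the function $R_q(w)(\sigma\cdot q^\perp)\chi_2(H)\phi$ extends holomorphically across it for all large real $q$. The spectral theorem gives locally uniform bounds for these extensions. For nonreal $w$ the function is entire in $q\in\C^2$ by Lemma \ref{res}(i). By Lemma \ref{hartogs} it extends across the interval for every $q$. So \eqref{sq} holds for all $q\in\R^2$.

Let $\chi_2$ increase to $1$ and let $\delta\to0$. We obtain
\[
\chi_1(H_q)(\sigma\cdot q^\perp)\phi=0\quad\text{for all }\chi_1\in C_0^\infty(-\infty,\lambda),\ q\in\R^2 .
\]
Dividing by $|q|$ and letting $q\to0$ along the axes, we see that $\sigma_1$ and $\sigma_2$ preserve $\G$. Hence so does $\sigma_3$. The same identity says that $U(q)(\sigma\cdot q^\perp)$ preserves $\G$. Hence so does $U(q)$.

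The closure of $\G$ is now invariant under $e^{itH}$, $\sigma_j$ and $U(q)$. Therefore $\chi_1(H_q)\sigma_je^{itH}\phi=0$, and the terms of \eqref{vertex} without $v$ vanish. What remains is \eqref{sq} with $\sigma\cdot v$ in place of $\sigma\cdot q^\perp$, for large $|q|$. Continuing to $q=0$ as before, we conclude that $\sigma\cdot v$ preserves $\G$. \qed

\section{Proof of asymptotic completeness}

In this section $V=0$ and $\rho$ is a Schwartz function. The letter $H$ denotes the full Hamiltonian, except in limit spaces.

\subsection{Outgoing photons}

The asymptotic fields are constructed by Cook's method, as in \cite{FGS1,AGG}. In the original picture \eqref{H} put
\[
a_t^\sharp(f)=e^{itH}a^\sharp(e^{-it|k|}f)e^{-itH},\qquad f\in\mathcal T .
\]
The conjugation by $e^{ix\cdot\Pp}$ preserves $\D$, so these operators are equicontinuous on $\D$ by Lemma \ref{reg}.

The time derivative of $a_t^\sharp(f)$ is the conjugate by $e^{itH}$ of a linear combination of the components of the velocity and the spin. The coefficients have the form $\int h(k)e^{\pm i(t|k|-k\cdot x)}dk$, with $h$ smooth and compactly supported off the axis. Integration by parts in $(k_1,k_2)$ shows that they are $O((1+|x'|^2)t^{-2})$, uniformly in $x_3$. Now $x'$ is the sum of the conserved guiding centre and an operator which is continuous on $\D$. So the derivative is integrable on the vectors of $\D$ which are also smooth for the guiding centre, and these are dense in $\D$. By equicontinuity and interpolation, the limits
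\[
a_+^\sharp(f)\phi=\lim_{t\to+\infty}a_t^\sharp(f)\phi
\]
exist in the topology of $\D$ for all $\phi\in\D$. Products converge to products.

The operators $a^\sharp_+(f)$ extend by continuity to all square integrable $f$ with compact support in $\R^3\setminus\{0\}$. They satisfy the canonical commutation relations, and
\begin{equation}\label{cov}
e^{i(tH+sP_3)}a_+^\sharp(f)e^{-i(tH+sP_3)}=a^\sharp_+\big(e^{i(t|k|+sk_3)}f\big).
\end{equation}

The following bound is of a standard kind, cf.\ \cite{DG}. The integral in it is the squared Hilbert--Schmidt norm of $f\mapsto c(|k|^{1/2}f)\phi$.

\begin{lemma}\label{quanta}
Let $(L,c)$ be either $(H,a_+)$, or $(\Hp,a)$ in a limit space, and let $0<R\le\infty$. Let $\M$ be a closed subspace which reduces $L$ and on which $L\ge\mu$. Suppose that $c(f)$ maps the vectors of $\M$ with compact spectral support into $\M$ whenever $f$ has compact support in $\{0<|k|<R\}$. Then
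\[
\int_{|k|<R}|k|\,\|c(k)\phi\|^2dk\le\la\phi,(L-\mu)\phi\ra,\qquad\phi\in\M\cap D(L).
\]
\end{lemma}

\begin{proof}
Let $\phi\in\M$ have spectral support in $[\mu,\mu+\eta]$. Take finitely many orthonormal $f_j$ as in the statement, supported in $\{|k|\ge\omega_j\}$ with $\omega_j>0$, and put $c_j=c(f_j)$. By covariance $c_j$ lowers $L$ by at least $\omega_j$. Hence $c^\alpha\phi=0$ for every multi-index with $\alpha\cdot\omega>\eta$.

The operator $S=\sum\omega_jc_j^*c_j$ satisfies
\[
S\,c^{*\alpha}c^\alpha\phi=(\alpha\cdot\omega)\,c^{*\alpha}c^\alpha\phi+\sum_j\omega_j\,c^{*\alpha}c_j^*c_jc^\alpha\phi .
\]
So it leaves the finite-dimensional span of the vectors $c^{*\alpha}c^\alpha\phi$ invariant, and its eigenvalues there are at most $\eta$. As $S$ is symmetric, $\sum\omega_j\|c_j\phi\|^2\le\eta\|\phi\|^2$. Using orthonormal bases of thin spherical shells, we see that the integral is at most $\eta\|\phi\|^2$.

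The integral is a quadratic form invariant under $e^{itL}$, so it is additive over disjoint spectral intervals. Cutting $\phi$ into short spectral intervals gives the assertion.
\end{proof}

\subsection{The energy of the photon cloud}

We return to the picture \eqref{Hco}. Put $(\ba\phi)(k,\mu)=|k|^{1/2}a_\mu(k)\phi$, and let $\bH=H_{-k}+|k|$ act on vector-valued functions of $(k,\mu)$. Formula \eqref{pt1} reads $\ba H=\bH\ba+\Gamma$, where
\[
\Gamma(k,\mu)=-\frac{g\rho(k)}{2\pi}\Big(\epsilon_\mu(k)\cdot v-\tfrac12(\sigma\cdot k)(\sigma\cdot\epsilon_\mu(k))\Big).
\]
Fix $\lambda<E_0+\frac12$ and a function $\chi_0\in C_0^\infty(-\infty,E_0+\frac12)$, with values in $[0,1]$, which equals $1$ near $[E_0,\lambda]$. Let $\chi$ be multiplication by $\chi_0(H_{-k})$. It commutes with $\bH$. Define the quadratic form
\[
C(t)=\Gamma^*e^{it\bH}\chi^2\Gamma=\int^\oplus C_P(t)\,dP .
\]
The next lemma expresses that the electron is slower than light. It is proved in the appendix.

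\begin{lemma}\label{decay}
There are $m$ and $C$, independent of $P$, such that
\[
|\la\phi,C_P(t)\phi'\ra|\le C(1+|t|)^{-5/2}\|\phi\|_m\|\phi'\|_m .
\]
\end{lemma}

\begin{lemma}\label{noloss}
Let $\psi_n$ be unit vectors whose joint spectral supports for $(H,P_3)$ shrink to $(\lambda,P)$. Suppose that $\int|k|\,\|a_+(k)\psi_n\|^2dk\to0$. Then there are times $t_n$ with the following property. In the limit space of $H(P)$ with $\mathfrak M=L^2(\R)$, the vector $\Psi=(e^{-it_nH}\psi_n)$ satisfies $H\Psi=\lambda\Psi$, and equality holds for it in \eqref{fatou}.
\end{lemma}

\begin{proof}
The eigenvalue equation holds for any choice of $t_n$, because $H-H(P)=(P_3-P)v_3+\frac12(P_3-P)^2$, with $v_3$ taken at $P$.

Fix $n$ and write $\psi(t)=e^{-itH}\psi_n$. Put
\[
\xi(t)=e^{it\bH}\chi\ba\psi(t),\qquad F(t)=e^{it\bH}\chi\Gamma\psi(t),
\]
so that $\xi'=-iF$. The annihilation operator of the original picture is $e^{-ik\cdot x}a(k)$, and $H_{-k}=e^{ik\cdot x}He^{-ik\cdot x}$. Hence the bounded family $\xi(t)$ converges weakly to $\xi_+=\chi e^{ik\cdot x}|k|^{1/2}a_+(k)\psi_n$. Thus
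\[
\xi(t)=\xi(0)-i\int_0^tF=\xi_++i\int_t^\infty F ,
\]
where the last integral converges weakly. It follows that
\begin{multline*}
\|\xi(t)\|^2=\la\xi(t),\xi_+\ra+\la\xi(0),\xi(t)-\xi_+\ra\\
-\int_0^tds\int_t^\infty ds'\,\la\psi(s),C(s'-s)\psi(s')\ra .
\end{multline*}
Choose $t=t_n\ge n$ so large that the second term is at most $1/n$ in modulus. The first term tends to $0$ with $n$ by assumption.

For fixed $s$ the form $C_P(s)$ is a norm convergent integral over $k$ and is continuous in $P$. So it passes to the limit space. The integrands above are equicontinuous, and Lemma \ref{decay} provides an integrable majorant. Therefore
\begin{equation}\label{lim}
\lim_{\mathcal U}\|\chi\ba e^{-it_nH}\psi_n\|^2=-\int_0^\infty s\,e^{-i\lambda s}\la\Psi,C_P(s)\Psi\ra\,ds .
\end{equation}

In the limit space $(\bH-\lambda)\ba\Psi=-\Gamma\Psi$. Put $h(s)=\la\chi\ba\Psi,e^{is(\bH-\lambda)}\chi\ba\Psi\ra$. Then the right side of \eqref{lim} is $\int_0^\infty sh''(s)\,ds$. The operator $\bH$ is unitarily equivalent to $H(P-k_3)+|k|$, which is absolutely continuous, so $h(s)\to0$. Since $h''=O(s^{-5/2})$, also $sh'(s)\to0$. The integral therefore equals $h(0)=\|\chi\ba\Psi\|^2$.

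On the range of $1-\chi^2$ the operator $\bH-\lambda$ is bounded below by a positive constant. For $\phi_n=e^{-it_nH}\psi_n$ we have $(\bH-\lambda)\ba\phi_n=-\Gamma\phi_n+o(1)$. Hence
\begin{align*}
\lim_{\mathcal U}\la\ba\phi_n,(1-\chi^2)\ba\phi_n\ra&=\la\Gamma\Psi,(1-\chi^2)(\bH-\lambda)^{-2}\Gamma\Psi\ra\\
&=\la\ba\Psi,(1-\chi^2)\ba\Psi\ra .
\end{align*}
Adding the two parts gives $\la\Psi,\Hp\Psi\ra=\lim_{\mathcal U}\|\ba\phi_n\|^2=\|\ba\Psi\|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{AC}}

Let $\M$ be the orthogonal complement of all vectors $a_+^*(f_1)\cdots a_+^*(f_n)\phi$ with $n\ge0$, $f_j\in\mathcal T$ and $\phi\in\mathcal L_\varepsilon$. By \eqref{cov}, $\M$ reduces $H$ and $P_3$. The operators $a_+(f)$ map its vectors of bounded energy into $\M$. It suffices to prove that $H\ge E_0+\min(\Lambda,\frac12)$ on $\M$.

Suppose that $\lambda=\inf\spec(H|_\M)$ is smaller. By \eqref{form}, the joint spectrum of $(H,P_3)$ in $\M$ contains a point $(\lambda,P)$. Since $\M\perp\mathcal L_\varepsilon$ and $E$ is continuous,
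\begin{equation}\label{gap}
\lambda\ge E(P)+\varepsilon .
\end{equation}
Choose unit vectors $\psi_n\in\M$ whose joint spectral supports shrink to $(\lambda,P)$. By Lemma \ref{quanta} they satisfy the hypothesis of Lemma \ref{noloss}. Let $\Psi$ be the resulting vector, and let $\K$ be the subspace associated with it by Theorem \ref{key}. By \eqref{free}, $a(k)\Psi=0$ for $|k|>\Lambda$.

Put $\mu=\inf\spec(\Hp|_\K)$. Lemmas \ref{noloss} and \ref{quanta} give
\[
\la\Psi,\Hp\Psi\ra=\int_{|k|<\Lambda}|k|\,\|a(k)\Psi\|^2dk\le\la\Psi,(\Hp-\mu)\Psi\ra .
\]
So $\mu=0$: the space $\K$ contains approximate photon vacua.

By the Stone--von Neumann theorem $\K=L^2(\R,\C^2)\otimes\K_{ph}$, where $\Pi_1$, $\Pi_2$ and $\sigma$ act on the first factor and the photon operators on the second. Choose unit vectors $\Upsilon_j\in\K_{ph}$ in the spectral subspace $\{\Hp\le1/j\}$. Let $\Xi\in L^2(\R,\C^2)\otimes\F$ be a finite sum of vectors
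\[
u\otimes a^*(f_1)\cdots a^*(f_n)\Omega_{ph} ,
\]
where $u$ is a Schwartz function, the $f_i$ are compactly supported in $\{0<|k|<\Lambda\}$, and $\Omega_{ph}$ is the vacuum. Let $\Xi_j\in\K$ be the same expression with $\Upsilon_j$ in place of $\Omega_{ph}$.

The vectors $\Hp\Upsilon_j$, $\Pp\Upsilon_j$ and $a(f)\Upsilon_j$, $f\in\mathfrak h$, tend to $0$. Commuting these operators to the right, we find
\[
\|\Xi_j\|\to\|\Xi\|,\qquad\la\Xi_j,H\Xi_j\ra\to\la\Xi,H(P)\Xi\ra .
\]
Here we have omitted the guiding centre factor, on which $H(P)$ acts trivially. By Theorem \ref{key}(ii), $\la\Xi,H(P)\Xi\ra\ge\lambda\|\Xi\|^2$. The vectors $\Xi$ form a core for $H(P)$ in $\HH^<$. With \eqref{free} we obtain $E(P)\ge\lambda$, which contradicts \eqref{gap}. \qed

\appendix

\section{Decay of the current correlation}

We prove Lemma \ref{decay}. Put
\[
S_t(P)=e^{itH(P)}\chi_0^2(H(P))=\int e^{iPy}\hat S_t(y)\,dy .
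\]
This function is smooth in $P$, and by \eqref{form} it vanishes for large $|P|$. We claim that there is $c<1$ such that, for $|t|\ge1$ and every $K$,
\begin{gather}
\int_{|y|\le c|t|}\|\hat S_t(y)\phi\|\,dy\le C|t|^{1/2}\|\phi\|,\label{in}\\
\|\hat S_t(y)\|\le C_K|y|^{-K}\quad\text{for }|y|\ge c|t| .\label{out}
\end{gather}
The first bound follows from the Schwarz inequality and Plancherel's theorem.

The second is a maximal velocity estimate. The inequalities $H(P+s)\ge E_0$, $s\in\R$, imply
\[
\la\phi,v_3\phi\ra^2\le2\la\phi,(H(P)-E_0)\phi\ra\quad\text{for }\|\phi\|=1 .
\]
Let $\re z$ lie near the support of $\chi_0$, let $s$ be small, and put
\[
f=(H(P+is)-z)\phi=(H(P)+isv_3-\tfrac12s^2-z)\phi .
\]
If $\|f\|$ is small, the real part of $\la\phi,f\ra$ gives $|\la\phi,v_3\phi\ra|\le c_0$ with a constant $c_0<1$. The imaginary part then gives $\|f\|\ge|\im z|-c_0|s|$. The same holds for the adjoint. Hence, for small $s$ and $\im z$,
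\[
\|(H(P+is)-z)^{-1}\|\le(|\im z|-c_0|s|)^{-1}\quad\text{if }|\im z|>c_0|s| .
\]

Choose $c_0<c_1<c<1$, and let $\beta\in C_0^\infty(\R)$ equal $1$ on the support of $S_t$. By Stone's formula, $\hat S_t(y)$ is a constant times the difference of the two integrals
\[
\iint\beta(P)\chi_0^2(w)\,e^{itw-iPy}\,(H(P)-w\mp i0)^{-1}dw\,dP .
\]
Take an almost analytic extension of $\beta\chi_0^2$. Apply Stokes' formula along
\[
(P,w)\mapsto(P-is\operatorname{sgn}y,\ w\pm ic_1s),\qquad s\ge0,
\]
as in \cite[Theorem 8.1.6]{Ho}. For $|y|\ge c|t|$ the exponential is at most $e^{-(1-c_1/c)s|y|}$ in modulus, and the resolvent is $O(1/s)$. So both integrals are bounded by $C_K\int_0^\infty s^{K-1}e^{-(1-c_1/c)s|y|}ds$. This proves \eqref{out}.

Now write $k=\omega n$ with $\omega>0$ and $n=(n',n_3)\in S^2$. We have
\[
H(P)_{-k}=e^{i\omega n'\cdot Y}H(P-\omega n_3)e^{-i\omega n'\cdot Y}.
\]
For fixed $n$ and $\mu$, the function
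\[
h(\omega)=(1+\omega^2)\,e^{-i\omega n'\cdot Y}\,\Gamma(\omega n,\mu)\phi
\]
extends to a vector-valued Schwartz function on $\R$. Each of its seminorms is bounded by some $C\|\phi\|_m$, uniformly in $n$ and $P$. Define $h'$ in the same way from $\phi'$. The contribution of $(n,\mu)$ to $\la\phi,C_P(t)\phi'\ra$ is
\[
\int_0^\infty\frac{\omega^2e^{it\omega}}{(1+\omega^2)^2}\,\la h(\omega),S_t(P-\omega n_3)h'(\omega)\ra\,d\omega .
\]
Three integrations by parts show that $\int_0^\infty\omega^2(1+\omega^2)^{-2}e^{is\omega}d\omega=O((1+|s|)^{-3})$. Inserting the Fourier representations of $h$, $h'$ and $S_t$, we bound the contribution by
\[
C\iiint\frac{\|\hat h(r)\|\ \|\hat S_t(y)\hat h'(r')\|}{(1+|t-n_3y+r'-r|)^3}\,dr\,dr'\,dy .
\]
In the region $|y|\le c|t|$, $|r|+|r'|\le\frac12(1-c)|t|$, the denominator is at least a constant times $|t|^3$. By \eqref{in} this region contributes $O(|t|^{-5/2})$. The rest is $O(|t|^{-3})$ by \eqref{in}, \eqref{out} and the rapid decay of $\hat h$ and $\hat h'$. Integrating over $n$ and summing over $\mu$ proves the lemma for $|t|\ge1$. For $|t|\le1$ it is obvious. \qed

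\end{document}
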